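\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ee}{\mathrm e}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\begin{document}
\title{Smooth solutions to three-dimensional monotone mean field games
with couplings of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove existence and uniqueness of smooth finite-energy solutions on
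$(0,T)\times\T^d$, $d\le3$, for viscous mean field games with uniformly
convex Hamiltonians of quadratic growth and any nonnegative monotone local
coupling. There may be any number of populations. The coupling need not be
a gradient and is subject to no growth condition. The horizon and the data
are arbitrary. At interior times the densities satisfy a H\"older bound
that does not depend on the values of the coupling at high density.
For one population with $f'\le C(1+f)^{6/5}$ at infinity, the solution is
smooth up to $t=0$ and $t=T$. This condition admits all powers, all iterated
exponentials, and functions growing faster than any prescribed rate.
Monotonicity bounds the Fisher information of the density with respect to
time. It then places $\sqrt m$ in $L^4_tH^2\cap W^{1,\infty}_tL^2$, a space
of bounded functions in dimension three.
\end{abstract}

\section{Introduction}\label{sec:intro}

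We consider $N$ populations of agents who move on the torus
$\T^d=\R^d/\mathbb Z^d$ by controlled diffusion. Each agent pays a running
cost determined by the densities of all populations at its current position.
The cost is monotone, so that crowding is penalized. We prove that for
$d\le3$ the equilibrium is smooth, however fast this cost grows.

Let $u_i$ and $m_i$ be the value function and the density of the $i$th
population, and let $m=(m_1,\dots,m_N)$. With diffusion constants $\nu_i>0$,
the equilibrium equations of Lasry and Lions \cite{LL} and Huang, Malham\'e
and Caines \cite{HMC} on $Q=(0,T)\times\T^d$ are
\begin{subequations}\label{eq:model}
\begin{align}
 -\partial_tu_i-\nu_i\Delta u_i+H_i(x,Du_i)&=f_i(m),\label{eq:HJ}\\
 \partial_tm_i-\nu_i\Delta m_i-\Div\bigl(m_iD_pH_i(x,Du_i)\bigr)&=0 .
 \label{eq:FP}
\end{align}
\end{subequations}
We prescribe
\begin{equation}\label{eq:data}
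 m_i(0)=m_{0,i},\qquad u_i(T)=u_{T,i},
\end{equation}
where $u_{T,i}$ is smooth and $m_{0,i}$ is a smooth positive probability
density. The Hamiltonians are smooth and satisfy
\begin{equation}\label{eq:H}
 \Lambda^{-1}\mathrm{Id}\le D^2_{pp}H_i\le\Lambda\,\mathrm{Id},\qquad
 |D^2_{xp}H_i|^2+|D^2_{xx}H_i|\le\Lambda(1+|p|)^\sigma
\end{equation}
with $\Lambda\ge1$ and $\sigma\in\{1,2\}$. The value $\sigma=1$ covers
$H_0(p)+B(x)\cdot p+V(x)$, and $\sigma=2$ also covers $A(x)p\cdot p$.
The coupling $f:[0,\infty)^N\to[0,\infty)^N$ is continuous, smooth on
$(0,\infty)^N$, and monotone:
\begin{equation}\label{eq:monotone}
 \bigl(f(a)-f(a')\bigr)\cdot(a-a')\ge0\qquad(a,a'\in[0,\infty)^N).
\end{equation}
A coupling that is only bounded below is reduced to this case by adding
the same constant to $f_i$ and $H_i$. These assumptions hold throughout.

\subsection*{Main result}
The following class requires smoothness at interior times and prescribes
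the data in $L^1$.

\begin{definition}[Smooth finite-energy solution]\label{def:solution}
A pair $(u,m)$ is a smooth finite-energy solution if
$u_i,m_i\in C^\infty(Q)$, $m_i>0$ in $Q$, equations
\eqref{eq:model}--\eqref{eq:data} hold, and for every $i$ the following
conditions are met. The function $u_i$ is bounded below and belongs to
$C([0,T];L^1)$, the map $t\mapsto m_i(t)$ is weakly continuous from $[0,T]$
to $L^1$, and $m_i(|Du_i|^2+f_i(m))\in L^1(Q)$.
\end{definition}

The size of the coupling at the densities present initially is measured by
\[
 \bar f=\max\{|f(a)|:\ 0\le a_i\le2\max m_{0,i}\text{ for all }i\}.
\]

\begin{theorem}\label{thm:main}
Let $d\le3$ and $T>0$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\item\label{itm:system} Let $N\ge1$ and $\sigma=1$. Then
\eqref{eq:model}--\eqref{eq:data} has exactly one smooth finite-energy
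solution. For $0<\tau<T/2$ it satisfies
\begin{equation}\label{eq:universal}
 \sup_{\tau\le t\le T-\tau}\bigl\|\sqrt{m_i(t)}\bigr\|_{C^{1/10}(\T^d)}
 \le C_\tau ,
\end{equation}
where $C_\tau$ depends on the coupling only through $\bar f$.
\item\label{itm:scalar} Let $N=1$ and $\sigma\le2$, and assume that
\begin{equation}\label{eq:slope}
 f'(s)\le\Lambda\bigl(1+f(s)\bigr)^{6/5}\qquad(s\ge1).
\end{equation}
Then \eqref{eq:model}--\eqref{eq:data} has exactly one smooth finite-energy
solution. It belongs to $C^\infty([0,T]\times\T^d)$, and $m>0$ on
$[0,T]\times\T^d$.
\end{enumerate}
\end{theorem}

The theorem makes no assertion for $d\ge4$, and part (\ref{itm:system})
does not assert smoothness at $t=0$ or $t=T$. We next explain which
couplings are admitted.

\begin{remark}\label{rem:growth}
Condition \eqref{eq:slope} holds for $s^\alpha$ with every $\alpha>0$, for
$\exp(s^\alpha)$ and for iterated exponentials. It does not restrict the
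growth of $f$. Given any smooth increasing function $\gamma\ge1$, the
function
\[
 f(s)=\left(\int_s^\infty\ee^{-r}\gamma(r)^{-1/5}\,dr\right)^{-5}
\]
satisfies $f\ge\gamma$ and $0\le f'\le5f^{6/5}$. Part (\ref{itm:system})
applies, for instance, to $f_i=\exp(m_1+\dots+m_N)$ and to
$f=(\ee^{m_1}+m_2,\,\ee^{m_2})$. The latter is not a gradient.
\end{remark}

\subsection*{Relation to earlier work}
For one population, weak solutions with increasing local couplings were
constructed by Porretta \cite{Por} and by Cardaliaguet, Graber, Porretta
and Tonon \cite{CGPT}. When $H=|p|^2/2$, Cardaliaguet, Lasry, Lions and
Porretta obtained classical solutions in every dimension with no
restriction on the growth of the coupling \cite[Theorem 4.1]{CLLP}.
Their proof rests on the Hopf--Cole transformation, which is not available
for other Hamiltonians.

For general Hamiltonians of quadratic growth and $f(m)=m^\alpha$,
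classical solutions were known for $\alpha<2/(d-2)$, that is, for
$\alpha<2$ in dimension three. This range goes back to lectures of Lions,
as reported in \cite{GPSsub}. Gomes, Pimentel and S\'anchez-Morgado
\cite{GPSsub,GPSsuper} and Cirant and Goffi \cite[Theorem 1.4]{CG} treated
subquadratic and superquadratic Hamiltonians, also under upper bounds on
$\alpha$. Cirant and Goffi asked whether any such bound is needed. For
quadratic growth and $d\ge3$ the question is listed as open in the recent
survey of Goffi \cite[Section 3.2]{Gof}. Under \eqref{eq:H},
Theorem~\ref{thm:main} answers it in dimension three for couplings of
arbitrary growth, polynomial or not. We use the upper bound on
$D^2_{pp}H$, which is not required in \cite{CG}. Games with several
populations were studied by Cirant \cite{Cir} and by Achdou, Bardi and
Cirant \cite{ABC}. We know of no earlier smoothness theorem for
time-dependent systems with a general unbounded monotone coupling.

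The estimate obtained by differentiating \eqref{eq:model} in space is the
second-order estimate of Lions, see \cite{GPV}. Estimates based on
translations in time appear, for first-order games, in the work of
Prosinski and Santambrogio \cite{PS} and Graber and M\'esz\'aros \cite{GM}.
The inequality \eqref{eq:quartic} below is due in this form to Winkler
\cite{Win}. Huang and Zhou \cite[Proposition 3.3]{HZ} combine it with a
Fisher information identity to bound the square root of a fluid density in
$L^2_tH^2$, and hence the density in $L^2_tL^\infty$. We need the same
$H^2$ bound with a higher exponent in time. Our exponential weights play
the role of the powers of the Hopf--Cole variables in \cite{CLLP}.
The uniqueness proof is the monotonicity argument of \cite{LL}, justified
by truncation as in \cite{Por}.

\subsection*{Outline of the proof}
We describe the argument for one population. Put $h=\log m$, $g=Dh$ and
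$b=D_pH(x,Du)$. Differentiating \eqref{eq:model} in time and using
monotonicity gives
\[
 \frac d{dt}\int u_tm_t\le-\Lambda^{-1}\int m|Du_t|^2 .
\]
Thus $\int m|b_t|^2$ is locally integrable in time. This quantity bounds
the growth of $\int mh_t^2$, the Fisher information of $m$ with respect to
$t$, which is therefore locally bounded.

We then use the spatial identities at a fixed time, without integrating
them. The time derivatives occurring in them are controlled by the
preceding bounds, and we obtain
\begin{equation}\label{eq:intro-key}
 \int m|Dg|^2\le C\left(\int m|Du_t|^2\right)^{1/2}
 \left(\int m|g|^2\right)^{1/2}+C\int mh_t^2+C\int m(1+|Du|)^\sigma .
\end{equation}
For $\sigma=1$ the right-hand side is locally square integrable in time.
Hence $\sqrt m$ lies locally in $L^4_tH^2\cap W^{1,\infty}_tL^2$.
Interpolation gives $8/5$ derivatives in $L^2$ at every time, and
$8/5>3/2$. The coupling enters these steps only through a sign.

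To reach $t=0$ and $t=T$ we must bound $\int u_tm_t$ there. At $t=0$ this
integral contains a cubic term without a sign. We absorb it by showing
that $u(0)$ has small mean oscillation on small balls, uniformly along the
approximation. The proof is a De Giorgi iteration based on the inequality
$f(m)\le f(M)+mf(m)/M$, which holds for every nondecreasing $f\ge0$.
Condition \eqref{eq:slope} is used at $t=T$ and for the last term of
\eqref{eq:intro-key} when $\sigma=2$.

Section~\ref{sec:approx} introduces the approximations and
Section~\ref{sec:fisher} proves the density bound.
Sections~\ref{sec:initial} and~\ref{sec:terminal} treat the two endpoints.
The theorem is proved in Section~\ref{sec:proof}, using the standard
parabolic estimates collected in Appendix~\ref{app:parabolic}.

\subsection*{Notation}
The symbols $\int$ and $\iint$ without a domain denote integration over
$\T^d$ and $Q$, and $\|\cdot\|_q$ is the norm of $L^q(\T^d)$. Functions on
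$\T^d$ are identified with periodic functions on $\R^d$. We write $G_t$ for
the heat kernel of $\R^d$, and convolution with $G_0$ is the identity.
The population index is omitted in formulas that hold for each population,
and $\sum$ without an index is the sum over populations. Constants $C$ and
$c>0$ may change from line to line. They may depend on $N$, $T$, $\nu_i$,
$H_i$ and the data \eqref{eq:data}.

\section{Regular approximations and the energy estimate}\label{sec:approx}

\subsection{The approximate system}

By \eqref{eq:H} and Taylor's formula there are $0<c_0\le1\le C_0$ with
\begin{equation}\label{eq:structure}
 \begin{gathered}
 c_0|p|^2-C_0\le H\le C_0(1+|p|^2),\qquad |D_pH|\le C_0(1+|p|),\\
 p\cdot D_pH-H\ge c_0|p|^2-C_0 .
 \end{gathered}
\end{equation}
For $\varepsilon\ge0$ we replace the right-hand side of \eqref{eq:HJ} by
\begin{equation}\label{eq:F}
 F_i=G_\varepsilon*f_i(G_\varepsilon*m).
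\end{equation}
A solution of the resulting system with data \eqref{eq:data} is called
\emph{regular} if it is smooth on $\overline Q$ and all densities are
positive there. The symmetric part of the Jacobian of $f$ is nonnegative,
and $G_\varepsilon$ is even. Hence a regular solution satisfies
\begin{equation}\label{eq:sign}
 \sum\int\partial F\,\partial m\ge0\qquad
 \text{for }\partial\in\{\partial_t,\partial_1,\dots,\partial_d\}.
\end{equation}

\begin{proposition}\label{prop:regular}
A regular solution exists if $\varepsilon>0$ or if $f$ is bounded.
\end{proposition}

This is standard, and the proof is recalled in
Appendix~\ref{app:parabolic}. Until the end of Section~\ref{sec:fisher},
$(u,m)$ is a regular solution. The constants there are independent of
$\varepsilon$ and depend on $f$ only through an upper bound for $\bar f$.
We set
\[
 h=\log m,\qquad g=Dh,\qquad b=D_pH(x,Du),\qquad v=b+\nu g .
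\]
Then \eqref{eq:FP} reads $m_t=\Div(mv)$, and $\int m(t)=1$.

\subsection{The energy estimate}

Comparing the equilibrium with the stationary density $m_0$ bounds both
the control cost and the coupling cost.

\begin{lemma}\label{lem:energy}
For $0\le t\le T$,
\begin{equation}\label{eq:u-bounds}
 u(t)\ge u_T-C(T-t),\qquad
 \int u(t)\le\int u_T+\int_t^T\!\!\int F+C(T-t).
\end{equation}
Moreover,
\begin{equation}\label{eq:energy}
 \iint(1+m)\bigl(F+|Du|^2\bigr)+\iint m|g|^2
 +\sup_t\|u(t)\|_1+\sup_t\int m\log m\le C .
\end{equation}
\end{lemma}

\begin{proof}
The lower bound for $u$ follows from $F\ge0$ and the comparison principle.
If $\mu$ is a smooth solution of $\mu_t=\nu\Delta\mu+\Div(\mu\beta)$, then
\begin{equation}\label{eq:duality}
 \frac d{dt}\int u\mu=\int\mu\bigl(H(x,Du)-\beta\cdot Du-F\bigr).
\end{equation}
The choice $(\mu,\beta)=(1,0)$ gives the second inequality in
\eqref{eq:u-bounds}. Next subtract the identities for $(m,b)$ and
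$(m_0,-\nu D\log m_0)$ and integrate in time. The terms at $t=0$ cancel,
and those at $t=T$ are bounded by $2\|u_T\|_\infty$. By
\eqref{eq:structure} and the positivity of $m_0$,
\[
 \sum\iint(m-m_0)F+c\sum\iint(1+m)|Du|^2\le C .
\]
Consider the vectors $a=G_\varepsilon*m$ and $a_0=G_\varepsilon*m_0$.
Monotonicity gives $(a-2a_0)\cdot f(a)\ge-2a_0\cdot f(2a_0)\ge-C$.
Since $3(a-a_0)=(a+a_0)+2(a-2a_0)$, we obtain
\[
 3\sum\int(m-m_0)F=3\int(a-a_0)\cdot f(a)\ge\sum\int(m+m_0)F-C .
\]
This bounds the first term of \eqref{eq:energy}, and then
\eqref{eq:u-bounds} bounds $\|u(t)\|_1$. The remaining terms follow from
$\frac d{dt}\int m\log m=-\nu\int m|g|^2-\int m\,g\cdot b$ and Young's
inequality.
\end{proof}

\section{Fisher identities and the density bound}\label{sec:fisher}

We use the following functions of time. The first row concerns
derivatives in $x$ and the second derivatives in $t$:
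\begin{align*}
 I&=\sum\int m|g|^2,& K&=\sum\int m|Dg|^2,&
 S&=\sum\int m|D^2u|^2,& L&=\sum\int Du\cdot Dm,\\
 R&=\sum\int mh_t^2,& Z&=\sum\int m|Dh_t|^2,&
 \Theta&=\sum\int m|Du_t|^2,& J&=\sum\int u_tm_t .
\end{align*}
We also put $E=\sum\int m|v|^2$ and $X=\sum\int m(1+|Du|)^\sigma$.
Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:L1}
 \int_0^T(I+E+X)\,dt\le C .
\end{equation}

\subsection{Differential identities}

Each derivative of a regular solution solves the linearized system.
This yields one inequality from monotonicity and one from the
Fokker--Planck equation alone.

\begin{lemma}\label{lem:identities}
On $[0,T]$,
\begin{align}
 J'+c\,\Theta+\sum\int F_tm_t&\le0,&
 R'+cZ&\le C\Theta,\label{eq:time}\\
 L'+cS+\sum\int DF\cdot Dm&\le CX,&
 I'+cK&\le C(S+X).\label{eq:space}
\end{align}
\end{lemma}

\begin{proof}
Let $\partial$ be $\partial_t$ or $\partial_k$, and let $H_\partial$ be
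$0$ or $H_{x_k}(x,Du)$, respectively. The functions $y=\partial u$ and
$\mu=\partial m$ satisfy
\[
 y_t=-\nu\Delta y+b\cdot Dy+H_\partial-\partial F,\qquad
 \mu_t=\Div(\nu D\mu+\mu b+m\,\partial b).
\]
Integration by parts gives
\begin{equation}\label{eq:pairing}
 \frac d{dt}\int y\mu
 =-\int m\,\partial b\cdot Dy-\int\partial F\,\mu+\int H_\partial\,\mu .
\end{equation}
With $\xi=\partial h=\mu/m$ we have
$\mu_t=\Div(m\xi v+\nu mD\xi+m\,\partial b)$. Hence
\begin{equation}\label{eq:fisher}
 \frac d{dt}\int m\xi^2=\int(2\xi\mu_t-\xi^2m_t)
 =-2\nu\int m|D\xi|^2-2\int m\,D\xi\cdot\partial b .
\end{equation}
For $\partial=\partial_t$ we have $b_t=D^2_{pp}H\,Du_t$, and
\eqref{eq:time} follows from \eqref{eq:H} and Young's inequality.
For $\partial=\partial_k$ we have
\[
 \partial_kb=D^2_{pp}H\,D\partial_ku+D_pH_{x_k},\qquad
 \int H_{x_k}\partial_km
 =-\int m\bigl(H_{x_kx_k}+D_pH_{x_k}\cdot D\partial_ku\bigr).
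\]
After summation, the terms of \eqref{eq:pairing} containing an
$x$-derivative of $H$ are at most $C(X+\sqrt{SX})$ in modulus. Also
$\sum\int m|Db|^2\le C(S+X)$. This proves \eqref{eq:space}.
\end{proof}

The coupling terms in Lemma~\ref{lem:identities} are nonnegative by
\eqref{eq:sign}. A cutoff in time now controls the second row of
quantities.

\begin{lemma}\label{lem:interior-time}
For $0<\tau<T/2$,
\[
 \sup_{[\tau,T-\tau]}R+\int_\tau^{T-\tau}\Theta\,dt\le C_\tau .
\]
\end{lemma}

\begin{proof}
Since $m_t=\Div(mv)$, we have $J=-\sum\int mv\cdot Du_t$ and
$R=-\sum\int mv\cdot Dh_t$. Thus $|J|\le\sqrt{E\Theta}$ and
$R\le\sqrt{EZ}$. For $\zeta=t(T-t)$, \eqref{eq:time} and Young's
inequality give
\[
 (\zeta^2J)'+\tfrac c2\zeta^2\Theta\le CE,\qquad
 (\zeta^2R)'\le C\zeta^2\Theta+CE .
\]
Integrate the first inequality over $[0,T]$ and then the second over
$[0,t]$, using \eqref{eq:L1}.
\end{proof}

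\subsection{The density bound}

Integrating \eqref{eq:space} would only make $K$ integrable in time.
We obtain more by estimating $L'$ and $I'$ directly.

\begin{lemma}\label{lem:fixed-time}
At every time,
\begin{equation}\label{eq:fixed-time}
 \sum\|D^2\sqrt m\|_2^2\le CK,\qquad
 K\le C\bigl(\sqrt{\Theta I}+R+X\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Using $Dm=mg$ and $|\Div g|\le\sqrt3|Dg|$, we find
\[
 \int m|g|^4=-\int m\Div(|g|^2g)\le(2+\sqrt3)\int m|g|^2|Dg| .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:quartic}
 \int m|g|^4\le(2+\sqrt3)^2\int m|Dg|^2 .
\end{equation}
Since $D^2\sqrt m=\sqrt m\,(Dg/2+g\otimes g/4)$, the first assertion
follows. Next, differentiating the definitions and integrating by parts,
\[
 L'=\sum\int m\,(g\cdot Du_t-h_t\Delta u),\qquad
 I'=-\sum\int mh_t\,(2\Div g+|g|^2).
\]
Together with \eqref{eq:quartic}, these formulas give
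\begin{equation}\label{eq:derivatives}
 |L'|\le\sqrt{\Theta I}+C\sqrt{RS},\qquad |I'|\le C\sqrt{RK}.
\end{equation}
Insert them in \eqref{eq:space} and apply Young's inequality. We obtain
$S\le C(\sqrt{\Theta I}+R+X)$ and $K\le C(R+S+X)$.
\end{proof}

The square root of $\Theta$ in \eqref{eq:fixed-time} doubles the
integrability exponent of $K$. In dimension three this is enough.

\begin{proposition}\label{prop:density}
Let $\mathcal I\subset[0,T]$ be a closed interval of positive length, and
suppose that
\begin{equation}\label{eq:Gamma}
 \sup_{\mathcal I}R+\int_{\mathcal I}(\Theta+X^2)\,dt\le\Gamma .
\end{equation}
Then $\|\sqrt{m_i(t)}\|_{C^{1/10}}\le C$ for all $i$ and all
$t\in\mathcal I$, where $C$ may also depend on $\Gamma$ and
$|\mathcal I|$.
\end{proposition}

\begin{proof}
By \eqref{eq:fixed-time} and \eqref{eq:L1}, $\int_{\mathcal I}K\,dt\le C$.
Then \eqref{eq:derivatives} gives $\int_{\mathcal I}|I'|\,dt\le C$, so
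$\sup_{\mathcal I}I\le C$. A second application of \eqref{eq:fixed-time}
yields $\int_{\mathcal I}K^2\,dt\le C$. For $w=\sqrt{m_i}$ we therefore
have
\[
 \|w\|_2=1,\qquad \sup_{\mathcal I}\|w_t\|_2^2\le\Gamma/4,\qquad
 \int_{\mathcal I}\|D^2w\|_2^4\,dt\le C .
\]
For $j\ge0$ let $\Pi_j$ be the projection on the Fourier modes
$2^j\le|k|<2^{j+1}$. Given $t\in\mathcal I$ and $0<\ell\le|\mathcal I|$,
there is $s\in\mathcal I$ with $|s-t|\le\ell$ and
$\|D^2w(s)\|_2\le C\ell^{-1/4}$. Hence
\[
 \|\Pi_jw(t)\|_2\le\|w(t)-w(s)\|_2+\|\Pi_jw(s)\|_2
 \le C\ell+C2^{-2j}\ell^{-1/4}.
\]
The choice $\ell=|\mathcal I|2^{-8j/5}$ gives
$\|\Pi_jw(t)\|_2\le C2^{-8j/5}$. Since $d\le3$, the range of $\Pi_j$
contains at most $C2^{3j}$ modes. Consequently
\[
 \|\Pi_jw(t)\|_\infty+2^{-j}\|D\Pi_jw(t)\|_\infty
 \le C2^{3j/2}2^{-8j/5}=C2^{-j/10}.
\]
Summation over $j$ bounds $\|w(t)\|_\infty$ and gives
\[
 |w(t,x)-w(t,y)|\le C\sum_{j\ge0}2^{-j/10}\min\{1,2^j|x-y|\}
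 \le C|x-y|^{1/10}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:interior}
If $\sigma=1$, every regular solution satisfies \eqref{eq:universal}.
\end{corollary}

\begin{proof}
Each density has unit mass, so $X^2\le C\sum\int m(1+|Du|^2)$.
Lemmas~\ref{lem:energy} and~\ref{lem:interior-time} give \eqref{eq:Gamma}
on $[\tau,T-\tau]$.
\end{proof}

\section{Estimates at the initial time}\label{sec:initial}

In this section and the next, the hypotheses of
Theorem~\ref{thm:main}(\ref{itm:scalar}) are in force and $\sigma=2$.
Rescaling time, adding $1$ to $f$ and $H$, and enlarging $\Lambda$, we may
assume that $\nu=1$, $f\ge1$ and $f'\le\Lambda f^{6/5}$ on $[1,\infty)$.
For $n\ge1$ choose a bounded smooth function $\chi_n$ with
$0\le\chi_n'\le1$ and $\chi_n(s)=s$ for $s\le n$. Then $f_n=f\circ\chi_n$
is bounded and nondecreasing, and
\begin{equation}\label{eq:fn}
 1\le f_n\le f,\qquad f_n=f\ \text{on }[0,n],\qquad
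 f_n'\le\Lambda f_n^{6/5}\ \text{on }[1,\infty).
\end{equation}
Let $(u,m)$ be a regular solution for $f_n$ with $\varepsilon=0$, so that
$F=f_n(m)$. Constants may now depend on $f$, but never on $n$.
Distinguishing the cases $m\le M$ and $m>M$, we have
\begin{equation}\label{eq:split}
 F\le f(M)+M^{-1}mF\qquad(M>0).
\end{equation}

\subsection{Exponential weights}

Set
\[
 \lambda=c_0/2,\qquad W=\ee^{\lambda u},\qquad\phi=\ee^{-C_0u}.
\]
By \eqref{eq:structure} and $F\ge0$,
\begin{equation}\label{eq:subcaloric}
 -W_t-\Delta W+\lambda^2W|Du|^2\le(F+C_0)W,\qquad
 -\phi_t-\Delta\phi\le C_0^2\phi .
\end{equation}
Let $\eta$ be the multiple of $\exp(-\sqrt{1+|x|^2})$ with integral one
over $\R^d$. Fix $x_0\in\R^d$ and put $\eta_r(x)=r^{-d}\eta((x-x_0)/r)$.
No constant below depends on $x_0$. The source $FW$ in
\eqref{eq:subcaloric} will be handled by \eqref{eq:split} and the
following bound for $mFW$.

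\begin{lemma}\label{lem:weights}
There is a constant $C_1$ such that, for $0<r\le\min\{1,\sqrt T\}$,
\begin{equation}\label{eq:weighted}
 \int_0^{r^2}\!\!\int_{\R^d}\eta_r\,mFW\le C_1\int_{\R^d}\eta_rW(0),
 \qquad \iint mFW\le C_1\int W(0).
\end{equation}
Moreover, $\sup_t\int(W+\phi)\le C$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\partial_t+\Delta-b\cdot D$. By \eqref{eq:structure},
\[
 \mathcal LW=\lambda W\bigl(H-b\cdot Du-F+\lambda|Du|^2\bigr)
 \le\lambda W\bigl(C_0-F-\lambda|Du|^2\bigr).
\]
Since $r|D\eta_r|+r^2|\Delta\eta_r|\le C\eta_r$, we also have
\[
 \mathcal L(\eta_rW)-\eta_r\mathcal LW
 =W\bigl(\Delta\eta_r+(2\lambda Du-b)\cdot D\eta_r\bigr)
 \le\eta_rW\bigl(\lambda^2|Du|^2+Cr^{-2}\bigr).
\]
Testing \eqref{eq:FP} with $\eta_rW$ therefore gives
\[
 \frac d{dt}\int_{\R^d}\eta_rmW+\lambda\int_{\R^d}\eta_rmFW
 \le Cr^{-2}\int_{\R^d}\eta_rmW .
\]
Gr\"onwall's inequality and the boundedness of $m_0$ prove the first
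estimate in \eqref{eq:weighted}. Testing with $W$ on $\T^d$ proves the
second.

By Lemma~\ref{lem:energy}, $\phi$ is bounded and $|\{u(t)>k\}|\le C/k$ for
$k>0$. The H\"older and Sobolev inequalities give
\[
 \int W\le\ee^{\lambda k}+Ck^{-2/3}\|\sqrt W\|_6^2
 \le\ee^{\lambda k}+Ck^{-2/3}\int W(1+|Du|^2).
\]
Hence $\int W\le\vartheta\int W|Du|^2+C_\vartheta$ for every
$\vartheta>0$. Integrate the first inequality of \eqref{eq:subcaloric}
over $(t,T)\times\T^d$. Use \eqref{eq:split} with $M=2C_1$, and take
$\vartheta=\lambda^2/(f(M)+C_0)$. By \eqref{eq:weighted},
\[
 \int W(t)\le C+\frac12\int W(0).
\]
Taking first $t=0$ and then an arbitrary $t$ completes the proof.
\end{proof}

\subsection{Decay of the mean oscillation}

The source of $W$ is small only in $L^1$, so we replace pointwise upper
bounds by bounds in the mean. Fix $0<\delta<1$. We call $A>0$ a
\emph{level} for a function $z\ge0$ at scale $r$ if
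\begin{equation}\label{eq:level}
 \sup_{0\le t\le r^2}\int_{\R^d}\eta_r\,\bigl(z(t)-A\bigr)_+\le\delta A .
\end{equation}
In that case $\int_{\R^d}\eta_rz(t)\le2A$ for $0\le t\le r^2$.

\begin{lemma}\label{lem:step}
There are $C_2\ge1$ and $0<c_2\le1/2$ depending only on $d$, and
$0<\theta\le1/2$ and $\kappa>0$ depending only on $d$ and $\delta$, with
the following property. Let $z,\psi\ge0$ be smooth and periodic in $x$,
with $-z_t-\Delta z\le\psi$ for $0\le t\le r^2$. Suppose that $A$ is a
level for $z$ at scale $r$ and that
$\int_0^{r^2}\!\int_{\R^d}\eta_r\psi\le\kappa A$. Set
\[
 q=\frac1{|B_r|}\int_{B_r(x_0)}\Bigl(1-\frac{z(r^2)}A\Bigr)_+,\qquad
 A'=(1+C_2\delta-c_2q)A .
\]
Then $A'$ is a level for $z$ at every scale $s\in[\theta^2r,\theta r]$.
\end{lemma}

\begin{proof}
By scaling we may take $r=A=1$ and $x_0=0$. Duhamel's formula gives
\[
 z(t)\le G_{1-t}*z(1)+Y(t),\qquad
 Y(t)=\int_t^1G_{\tau-t}*\psi(\tau)\,d\tau .
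\]
Since $G_\tau*\eta\le C\eta$ for $\tau\le1$, we have
$\int_{\R^d}\eta Y(t)\le C\kappa$. Let $t\le1/2$. Then
$G_{1-t}(x-y)\le C\ee^{|x|}\eta(y)$ for all $x,y$, and
$G_{1-t}(x-y)\ge c$ for $x,y\in B_1$. Writing
$z(1)=1+(z(1)-1)_+-(1-z(1))_+$, we obtain
\[
 G_{1-t}*z(1)\le1+C\delta\ee^{|x|}\ \text{on }\R^d,\qquad
 G_{1-t}*z(1)\le1+C_2\delta-c_2q=A'\ \text{on }B_1 .
\]
Now use $\eta_s\le s^{-d}\eta$. For $\theta^2\le s\le\theta\le1/2$,
\[
 \int_{\R^d}\eta_s\bigl(z(t)-A'\bigr)_+
 \le C\int_{|x|>1}\ee^{|x|}\eta_s+Cs^{-d}\kappa
 \le C\ee^{-1/(4\theta)}+C\theta^{-2d}\kappa .
\]
Choose $\theta$ and then $\kappa$ so that the last expression is at most
$\delta/2$. This suffices because $A'\ge1/2$.
\end{proof}

A level for $W$ bounds $u$ from above in the mean, and a level for $\phi$
bounds it from below. When the two bounds are far apart,
Lemma~\ref{lem:step} improves at least one of them.

\begin{proposition}\label{prop:vmo}
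For every $\delta_0>0$ there is $r_*>0$, independent of $n$ and $x_0$,
such that
\begin{equation}\label{eq:vmo}
 \inf_{k\in\R}\frac1{|B_s|}\int_{B_s(x_0)}|u(0)-k|\le\delta_0
 \qquad(0<s\le r_*).
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta$ be small, and take $\theta,\kappa$ from Lemma~\ref{lem:step}.
If $A$ and $B$ are levels for $W$ and $\phi$ at a scale
$r\le\min\{1,\sqrt T\}$, then \eqref{eq:split} and \eqref{eq:weighted}
give
\begin{gather*}
 \int_0^{r^2}\!\!\int_{\R^d}\eta_r(F+C_0)W
 \le2A\Bigl(r^2\bigl(f(M)+C_0\bigr)+\frac{C_1}M\Bigr),\\
 \int_0^{r^2}\!\!\int_{\R^d}\eta_rC_0^2\phi\le2Br^2C_0^2 .
\end{gather*}
Choose $M=4C_1/\kappa$, and then $r_0$ so small that the right-hand sides
are at most $\kappa A$ and $\kappa B$ for all $r\le r_0$. The last
assertion of Lemma~\ref{lem:weights} provides levels $A_0,B_0$ at scale
$r_0$ that are independent of $n$ and $x_0$. By \eqref{eq:subcaloric},
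Lemma~\ref{lem:step} can be applied repeatedly. It produces levels
$A_j,B_j$ at the scales $r_j=\theta^jr_0$. For $j\ge1$ they are levels at
every scale in $[r_{j+1},r_j]$. Put
\[
 k_j^+=\lambda^{-1}\log A_j,\qquad k_j^-=-C_0^{-1}\log B_j,\qquad
 \omega_j=k_j^+-k_j^- .
\]
Let $q_j,q_j'$ be the numbers $q$ of Lemma~\ref{lem:step} for $W,\phi$ at
scale $r_j$. Suppose that $\omega_j>0$. At each point either
$u\le k_j^+-\omega_j/2$ or $u\ge k_j^-+\omega_j/2$. As $C_0\ge\lambda$,
one of the ratios $W/A_j$ and $\phi/B_j$ is then at most
$\ee^{-\lambda\omega_j/2}$. Thus $q_j+q_j'\ge1-\ee^{-\lambda\omega_j/2}$.
Using $\log(1+x)\le x$, we find for either sign of $\omega_j$ that
\[
 \omega_{j+1}\le\omega_j+C_3\delta-c_3\min\{(\omega_j)_+,1\},
\]
with $C_3,c_3>0$ depending only on $d,c_0,C_0$. Assume
$2C_3\delta\le c_3$. Then $\omega_j$ decreases by at least $C_3\delta$
whenever $\omega_j\ge2C_3\delta/c_3$, and it never increases by more than
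$C_3\delta$. There is therefore $j_0\ge1$, independent of $n$ and $x_0$,
such that $\omega_j\le(2/c_3+1)C_3\delta$ for all $j\ge j_0$.

Finally, the inequality $x\le\ee^x-1$ gives
\begin{align*}
 |u-k_j^+|&\le(\omega_j)_++(u-k_j^+)_++(k_j^--u)_+\\
 &\le(\omega_j)_++\frac{(W-A_j)_+}{\lambda A_j}
   +\frac{(\phi-B_j)_+}{C_0B_j}.
\end{align*}
For $j\ge j_0$ and $r_{j+1}\le s\le r_j$, we conclude from
\eqref{eq:level} that $\int_{\R^d}\eta_s|u(0)-k_j^+|\le C\delta$, where
$C$ depends only on $d,c_0,C_0$. Since $\eta_s\ge cs^{-d}$ on $B_s(x_0)$,
a sufficiently small $\delta$ gives \eqref{eq:vmo} with $r_*=r_{j_0}$.
\end{proof}

\subsection{The initial boundary term}

Small mean oscillation gives a small constant in the
Gagliardo--Nirenberg inequality, as in \cite{Str}. This absorbs the cubic
term in $J(0)$.

\begin{proposition}\label{prop:initial}
The function $y=u(0)$ satisfies
\begin{equation}\label{eq:initial}
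 J(0)\le C-c\|D^2y\|_2^2,\qquad R(0)\le C\bigl(1+\|D^2y\|_2^2\bigr).
\end{equation}
\end{proposition}

\begin{proof}
At $t=0$ the equations give
\[
 u_t=-\Delta y+H(x,Dy)-f_n(m_0),\qquad m_t=\Delta m_0+\Div(m_0b).
\]
By \eqref{eq:H}, $|m_t|\le C(1+|Dy|+|D^2y|)$. The bound for $R(0)$ follows
from the positivity of $m_0$ and Poincar\'e's inequality. Two integrations
by parts and uniform convexity give
\[
 -\int\Delta y\,\Div(m_0b)=-\int D^2y:D(m_0b)
 \le-c\|D^2y\|_2^2+C\int(1+|Dy|)|D^2y| .
\]
The other terms of $J(0)$ are at most $C\int(1+|Dy|^2)(1+|Dy|+|D^2y|)$.
Hence
\begin{equation}\label{eq:cubic}
 J(0)\le-c_4\|D^2y\|_2^2+C_4\bigl(1+\|Dy\|_4^4\bigr).
\end{equation}
Let $\varrho_s$ be a standard mollifier supported in $B_s$, and let
$\mathcal M$ be the Hardy--Littlewood maximal function of $|D^2y|$. For
$s\le r_*$, \eqref{eq:vmo} gives
\[
 |Dy|\le|D\varrho_s*y|+|Dy-\varrho_s*Dy|\le C\delta_0s^{-1}+Cs\mathcal M ,
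\]
with $C$ depending only on $d$. At each point take
$s=\min\{r_*,(\delta_0/\mathcal M)^{1/2}\}$. Then
$|Dy|^2\le C\delta_0\mathcal M+C\delta_0^2r_*^{-2}$, and the maximal
inequality in $L^2$ yields
\[
 \|Dy\|_4^4\le C\delta_0^2\|D^2y\|_2^2+C\delta_0^4r_*^{-4}.
\]
The constants $c_4,C_4$ do not depend on $\delta_0$. Choosing $\delta_0$
small in \eqref{eq:cubic} proves the claim.
\end{proof}

\section{Estimates at the terminal time and global bounds}
\label{sec:terminal}

We keep the setting of Section~\ref{sec:initial} and define
\[
 P(s)=\int_0^sf_n(r)\,dr,\qquad\Phi=f_n(\max\{m,1\})^{2/5}.
\]
By \eqref{eq:fn}, $((f_n^{2/5})')^2\le\Lambda f_n'$ and
$(f_n^{4/5})'\le\Lambda f_n$ on $[1,\infty)$. Thus, for every first
derivative $\partial$ and almost everywhere,
\begin{equation}\label{eq:Phi}
 |\partial\Phi|^2\le\Lambda\,\partial F\,\partial m,\qquad
 \Phi^2\le C\bigl(1+P(m)\bigr),\qquad
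 0\le P(m)\le mF\le m\Phi^{5/2}.
\end{equation}
The spatial estimates reach both endpoints without a cutoff. Together with
conservation of the Hamiltonian, they control $\Phi(T)$.

\begin{lemma}\label{lem:hamiltonian}
We have $\iint|D\Phi|^2+\|\Phi(T)\|_2\le C$. At every time,
\begin{equation}\label{eq:XF}
 X\le C\Bigl(1+\int mF\Bigr),\qquad\int mF\le C\|\Phi\|_{15/4}^{5/2}.
\end{equation}
\end{lemma}

\begin{proof}
The quantities $L(0)=-\int u(0)\Delta m_0$ and $L(T)=-\int m(T)\Delta u_T$
are bounded by Lemma~\ref{lem:energy}. Integrating the two inequalities in
\eqref{eq:space} and using \eqref{eq:L1} and \eqref{eq:Phi}, we obtain
$\iint|D\Phi|^2\le C$ and $\sup_tI\le C$. The Sobolev inequality for
$\sqrt m$ gives $\sup_t\|m\|_3\le C$. The second estimate in
\eqref{eq:XF} now follows from H\"older's inequality.

The function $\mathcal H=\int(mH(x,Du)+Du\cdot Dm-P(m))$ is constant in
time, since
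\[
 \mathcal H'=\int m_t\,(H-\Delta u-F)+\int mv\cdot Du_t
 =\int m_tu_t-\int m_tu_t=0 .
\]
Averaging over $[0,T]$ and using \eqref{eq:energy} gives
$|\mathcal H|\le C$. At $t=T$ this implies $\int P(m(T))\le C$, and hence
$\|\Phi(T)\|_2\le C$. At an arbitrary time it implies
$cX\le C+\sqrt{XI}+\int mF$, which gives the first estimate in
\eqref{eq:XF}.
\end{proof}

We can now bound $J(T)$ from below and integrate \eqref{eq:time} over the
whole interval.

\begin{proposition}\label{prop:global}
There is a constant $M_*$, independent of $n$, such that $m\le M_*$ on
$\overline Q$.
\end{proposition}

\begin{proof}
At $t=T$ we have $u_t=a-F$, where $a=-\Delta u_T+H(x,Du_T)$. Both $a$ and
$b(T)$ are fixed smooth functions. Since $mDF=D(mF-P(m))$,
\[
 J(T)=\int m\,(\Delta a-b\cdot Da)+\int DF\cdot Dm
      -\int\bigl(mF-P(m)\bigr)\Div b .
\]
By \eqref{eq:Phi} and \eqref{eq:XF},
\[
 J(T)\ge\Lambda^{-1}\|D\Phi(T)\|_2^2-C\|\Phi(T)\|_{15/4}^{5/2}-C .
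\]
H\"older's inequality gives
\begin{equation}\label{eq:interpolation}
 \|\Phi\|_{15/4}^{5/2}\le\|\Phi\|_2^{3/4}\|\Phi\|_6^{7/4},\qquad
 \|\Phi\|_{15/4}^{5/2}\le\|\Phi\|_3^{3/2}\|\Phi\|_6 .
\end{equation}
As $7/4<2$ and $\|\Phi(T)\|_2\le C$, the first inequality and the Sobolev
inequality yield $J(T)\ge-C$. Integrating the first part of
\eqref{eq:time} and applying Proposition~\ref{prop:initial}, we obtain
\[
 \|D^2u(0)\|_2^2+\int_0^T\Theta\,dt+\iint F_tm_t\le C .
\]
Therefore $R(0)\le C$, and the second part of \eqref{eq:time} gives
$\sup_tR\le C$.

It remains to bound $X$ in $L^2(0,T)$. By \eqref{eq:Phi},
\eqref{eq:energy}, Lemma~\ref{lem:hamiltonian} and the last display,
$\Phi$ is bounded in $H^1(Q)$. Since $Q$ has dimension at most four,
$\Phi$ is bounded in $L^4(Q)$. Hence
$\frac d{dt}\int\Phi^3=3\int\Phi^2\Phi_t$ is bounded in $L^1(0,T)$, and
$\sup_t\|\Phi\|_3\le C$. Now \eqref{eq:XF} and the second inequality in
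\eqref{eq:interpolation} give $X\le C(1+\|\Phi\|_6)$, which is bounded in
$L^2(0,T)$. Proposition~\ref{prop:density} applies with
$\mathcal I=[0,T]$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct a solution in each case and then prove uniqueness for both.

\smallskip
\noindent\emph{Several populations.}
Assume the hypotheses of (\ref{itm:system}), and take regular solutions
with $\varepsilon\downarrow0$. They satisfy \eqref{eq:universal} by
Corollary~\ref{cor:interior}. By Lemma~\ref{lem:compact}, a subsequence
converges with all derivatives on compact subsets of $Q$ to a solution
$(u,m)$ of \eqref{eq:model} with positive densities. The limit satisfies
\eqref{eq:universal} and the lower bound in \eqref{eq:u-bounds}. Fatou's
lemma gives \eqref{eq:energy} with $F_i=f_i(m)$.

\smallskip
\noindent\emph{Initial and terminal values.}
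For every smooth $\varphi$ on $\T^d$, \eqref{eq:FP} and \eqref{eq:energy}
give $|\int\varphi\,(m(t)-m(s))|\le C_\varphi|t-s|^{1/2}$ along the
approximation. The entropy bound makes the densities uniformly
integrable. The limit is therefore weakly continuous in $L^1$ on $[0,T]$,
with $m(0)=m_0$.

Taking $a'=(M,\dots,M)$ in \eqref{eq:monotone} gives
$\sum_if_i(a)\le M^{-1}a\cdot f(a)+\sum_if_i(a')$. Hence
$\int_t^T\!\int F\le C/M+C_M(T-t)$, uniformly in $\varepsilon$. By
\eqref{eq:u-bounds},
\[
 \|u(t)-u_T\|_1\le C/M+C_M(T-t)\qquad(M>0).
\]
This passes to the limit, so $u(t)\to u_T$ in $L^1$ as $t\uparrow T$.
Finally $-u_t-\nu\Delta u\in L^1(Q)$, and Duhamel's formula from time
$T/2$ shows that $u(t)$ converges in $L^1$ as $t\downarrow0$. Thus $(u,m)$
is a smooth finite-energy solution.

\smallskip
\noindent\emph{One population.}
Under the hypotheses of (\ref{itm:scalar}), take $n\ge M_*$ in
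Proposition~\ref{prop:global}. Then $f_n(m)=f(m)$. The regular solution
for $f_n$ therefore solves \eqref{eq:model}--\eqref{eq:data} and has the
asserted regularity.

\smallskip
\noindent\emph{Uniqueness.}
Let $(u,m)$ and $(\tilde u,\tilde m)$ be smooth finite-energy solutions,
with drifts $b$ and $\tilde b$. By \eqref{eq:monotone},
\[
 \tilde m\cdot f(m)+m\cdot f(\tilde m)
 \le m\cdot f(m)+\tilde m\cdot f(\tilde m).
\]
All terms are nonnegative, so $\tilde m_if_i(m)\in L^1(Q)$. Fix a
population and let $\Psi_k(s)=k(1-\ee^{-s/k})$. On $(0,T)$,
\[
 \frac d{dt}\int\tilde m\,\Psi_k(u)
 =\int\tilde m\,\ee^{-u/k}
 \Bigl(H(x,Du)-\tilde b\cdot Du-f(m)-\frac\nu k|Du|^2\Bigr).
\]
The function $\Psi_k(u)$ is bounded and belongs to $C([0,T];L^1)$. The
family $\tilde m(t)$ is weakly compact in $L^1$, hence uniformly
integrable. Thus $\int\tilde m\,\Psi_k(u)$ is continuous on $[0,T]$. Its
endpoint values are bounded uniformly in $k\ge1$, because
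$|\Psi_k(u)|\le C|u|$. For large $k$ the expression in parentheses is at
least $\frac{c_0}4|Du|^2-f(m)-C(1+|\tilde b|^2)$. Fatou's lemma gives
$\tilde m|Du|^2\in L^1(Q)$, and dominated convergence then gives
\[
 \int u_T\tilde m(T)-\int u(0)m_0
 =\iint\tilde m\bigl(H(x,Du)-\tilde b\cdot Du-f(m)\bigr).
\]
The corresponding identities hold for the pairs $(u,m)$, $(\tilde u,m)$
and $(\tilde u,\tilde m)$. Add the two unmixed identities and subtract the
two mixed ones. The left-hand sides cancel, and uniform convexity yields
\[
 \iint(m-\tilde m)\cdot\bigl(f(m)-f(\tilde m)\bigr)
 +\frac1{2\Lambda}\sum\iint(m+\tilde m)|Du-D\tilde u|^2\le0 .
\]
Hence $Du=D\tilde u$ and $b=\tilde b$.

The difference $\mu=m-\tilde m$ solves $\mu_t=\nu\Delta\mu+\Div(\mu b)$,
so $\|\mu(t)\|_1$ is nonincreasing on $(0,T)$. Since $\mu(0)=0$, Duhamel's
formula gives $\|\mu(t)\|_1\le C\int_0^t(t-s)^{-1/2}\|\mu b(s)\|_1\,ds$.
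Therefore
\[
 \|\mu(\tau)\|_1\le\frac1\tau\int_0^\tau\|\mu(t)\|_1\,dt
 \le C\left(\int_0^\tau\!\!\int(m+\tilde m)|b|^2\right)^{1/2}
 \longrightarrow0\qquad(\tau\downarrow0).
\]
Thus $m=\tilde m$. Equation \eqref{eq:HJ} now shows that $u-\tilde u$ is
independent of time, and it vanishes at $t=T$.
\end{proof}

\appendix
\section{Parabolic theory for the approximate system}\label{app:parabolic}

Besides the linear $L^q$ and Schauder theories, we use two classical
results on a strip $[t_1,t_2]\times\T^d$.

First, let $u$ be a bounded strong solution of $-u_t-\nu\Delta u=a$ with
$|a|\le C(1+|Du|^2)$. Then $Du$ is bounded and H\"older continuous on
$[t_1,t_2-\tau]\times\T^d$, with bounds depending only on
$\nu,C,\tau$ and $\|u\|_\infty$. One may take $\tau=0$ if $u(t_2)$ is a
fixed smooth function \cite[Chapter V]{LSU}.

Second, let $m\ge0$ solve $m_t=\nu\Delta m+\Div(mb)$ with $|b|\le C$ and
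$\int m=1$. Then $m$ is bounded, bounded away from zero and H\"older
continuous on $[t_1+\tau,t_2]\times\T^d$, with bounds depending only on
$\nu,C,\tau$. One may take $\tau=0$ if $m(t_1)$ is a fixed smooth positive
function \cite{AS}, \cite[Chapter III]{LSU}.

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Let $\mathcal K$ be the closed convex set of
$\mu\in C(\overline Q;[0,\infty)^N)$ with $\int\mu_i(t)=1$ for all $i$ and
$t$. Under either hypothesis, $\mu\mapsto G_\varepsilon*f(G_\varepsilon*\mu)$
maps $\mathcal K$ continuously into a bounded subset of
$C(\overline Q;\R^N)$. With this right-hand side, solutions of
\eqref{eq:HJ} are bounded by the maximum principle. Their gradients are
bounded by the first result above. These bounds persist when $H$ is
truncated for large $|p|$, so \eqref{eq:HJ} has a unique strong solution.
Solve \eqref{eq:FP} with the resulting drift. By the second result, this
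defines a map from $\mathcal K$ into a compact subset of $\mathcal K$.
It is continuous by uniqueness for the two equations.

Schauder's theorem gives a fixed point. Its densities are positive and
H\"older continuous, so $F$ is H\"older continuous. Applying the Schauder
estimates alternately to the two equations gives smoothness on
$\overline Q$.
\end{proof}

The interior versions of the same estimates turn a bound on the densities
into compactness.

\begin{lemma}\label{lem:compact}
Fix $f$, and consider regular solutions whose densities are uniformly
bounded on each compact subset of $Q$. Then $u_i$, $m_i$, $1/m_i$ and all
their derivatives are uniformly bounded on each compact subset of $Q$.
\end{lemma}

\begin{proof}
By \eqref{eq:F}, $F$ is locally bounded. We have
$-u_t-\nu\Delta u\le F+C_0$ and $\sup_t\|u(t)\|_1\le C$. Duhamel's formula
therefore bounds $u$ locally from above, while \eqref{eq:u-bounds} bounds
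it from below. The two classical results give local H\"older bounds for
$Du$ and $m$, and a local positive lower bound for $m$. On each interior
strip, $G_\varepsilon*m$ then takes values in a fixed compact subset of
$(0,\infty)^N$, where $f$ is smooth. Convolution with $G_\varepsilon$ does
not increase H\"older norms. The interior Schauder estimates now bound all
derivatives by induction.
\end{proof}

\end{document}
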